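\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ko}{K^\circ}
\newcommand{\Koo}{K^{\circ\circ}}
\newcommand{\Kt}{\widetilde K}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Imaginaries in real closed valued fields with analytic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

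\begin{document}

\begin{abstract}
We describe the imaginaries of real closed valued fields equipped with restricted real analytic functions or with convergent separated power series. Each imaginary is a leaf of a definable system of differential equations and valuative differential inequalities, so these theories eliminate imaginaries in the sorts of leaves. We also show that, for the separated power series of Lipshitz and Robinson, no family of sorts of bounded dimension suffices.
\end{abstract}

\maketitle

\section{Introduction}

Beginning with Denef and van den Dries \cite{DD}, a long series of results has shown that a tame valued field stays tame when restricted analytic functions are added. Such expansions are $P$-minimal in the $p$-adic case \cite{DHM}, $C$-minimal in the algebraically closed case \cite{LR98} and, as Cubides Kovacsics and Haskell proved in \cite{CH}, weakly o-minimal in the real closed case. General frameworks are given in \cite{CL,CHR}.

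Imaginaries are the exception. Pure algebraically closed, real closed and $p$-adically closed valued fields eliminate imaginaries in the \emph{geometric sorts}, which consist of lattices and their reductions \cite{HHM06,Mellor,HMR}; see \cite{HR,Vicaria} for other henselian fields. The same sorts were expected to suffice in the analytic setting, until Haskell, Hrushovski and Macpherson \cite{HHM13} used the restricted exponential to construct an imaginary with no geometric code. To our knowledge, no description of the imaginaries of these analytic theories has been given since.

This article gives one in the real closed case. A \emph{Pfaffian system} on a definable set $U\subseteq K^n$ imposes, for each $j\le n$, one condition of the form
\begin{equation}\label{eq:system}
\theta_j=0,\qquad v(\theta_j)<r_j(x)\qquad\text{or}\qquad v(\theta_j)\le r_j(x),
\qquad\text{where }\ \theta_j=dx_j-\sum_{i<j}a_{ij}(x)\,dx_i .
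\end{equation}
Here $v$ is the valuation, written multiplicatively, and $a_{ij}$ and $r_j$ are definable functions to the field and the value group. Two points are on the same \emph{leaf} if they are joined by a chain of analytic paths obeying these conditions. We call the system \emph{integrable} when $U$ is foliated by analytic boxes tangent to it (Definition \ref{def:integrable}), and we prove that these boxes are then the leaves. Our main result (Theorem \ref{thm:EI}) can be stated informally as follows.

\begin{theorem*}
Let $K$ be a real closed valued field with restricted real analytic functions or with convergent separated analytic structure. Every imaginary of $K$ is interdefinable with a leaf of an integrable $\emptyset$-definable Pfaffian system.
\end{theorem*}

Thus an arbitrary definable quotient is determined by first order differential data. For example, the value group is the leaf space of $v(dx)\le v(x)$ on $K_{>0}$. Closed balls of nonzero radius correspond to the leaves of $v(dr)\le v(r)$, $v(dx)\le v(r)$ on $K_{>0}\times K$. The graphs of $x\mapsto b\exp(x-a)$ on balls $a+\Koo$, which are objects of the kind behind \cite{HHM13}, are the leaves of $v(dx)<1$, $dy=y\,dx$.

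One might hope to repair the geometric sorts by adding a few such examples. Our second result (Theorem \ref{thm:unbounded}) rules this out. By contrast, all geometric sorts have dimension at most one.

\begin{theorem*}
For the separated power series of Lipshitz and Robinson, and for every $d$, some imaginary is not coded in the sorts of dimension at most $d$. In particular, adding finitely many sorts to the geometric sorts does not eliminate imaginaries.
\end{theorem*}

The classification also has to involve foliations: the infinitesimal orbit of a polynomial vector field through a generic point remembers the foliation defined by that vector field (Proposition \ref{prop:remember}).

The central step is Theorem \ref{thm:boxes}: a nonempty set definable over imaginary parameters contains an analytic box definable over the same parameters. Its proof starts, like those in \cite{HHM06,Mellor}, from the description of unary definable sets going back to Holly \cite{Holly}. Our tangent module is an analogue of the Kobayashi--Royden metric \cite{Royden}, and our leaves are modelled on the orbits of Sussmann \cite{Sussmann} and the balls of Nagel, Stein and Wainger \cite{NSW}. We treat only real closed fields, and only the two kinds of analytic structure listed in Section \ref{sec:theories}. We do not give a differential criterion for a system to be integrable.

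Section \ref{sec:setting} fixes the theories and a class of analytic functions. Analytic boxes are constructed in Section \ref{sec:boxes}, and Section \ref{sec:leaves} shows that they can be recovered from their tangent modules. Elimination of imaginaries is deduced in Section \ref{sec:EI}. Section \ref{sec:further} contains the two complementary results.

\section{The setting}\label{sec:setting}

For a valued field $K$ we write $v\colon K\to\Gamma\cup\{0\}$ for the valuation, $\Ko$ for the valuation ring, $\Koo$ for its maximal ideal and $\res\colon\Ko\to\Kt$ for the residue map. The valuation of a tuple is the largest valuation of an entry. Points count as balls.

\subsection{The theories}\label{sec:theories}

Throughout, $\cT$ is one of the following complete theories.
\begin{enumerate}
\item[(I)] The theory of the ordered valued field $H=\R(\!(t^{\R})\!)$ with the restricted real analytic functions \cite{DMM} and a constant for $t$.
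\item[(II)] The theory, in the language $\mathcal L_{\cA}^{\le}$ of \cite{CH}, of a real closed field $K_0$ that is complete for a nontrivial valuation of rank one. Here $\cA=(A_{m,n})$ is a separated Weierstrass system \cite[Section 4.1]{CL} with $A_{0,0}=K_0^\circ$ and $A_{m,n}\subseteq K_0^\circ\langle x\rangle[\![\rho]\!]$, interpreted by evaluation. The main example is given by the rings of \cite{LR00}.
\end{enumerate}
In case (II), put $H=\Kt_0(\!(t^\R)\!)$. The field $K_0$ embeds in $H$ and the series of $\cA$ converge there. By elimination of valued field quantifiers \cite[Theorem 6.3.7]{CL} and model completeness of real closed valued fields \cite{CD}, any inclusion of real closed nontrivially valued fields with $\cA$-structure is elementary. So $H\models\cT$ in both cases.

We work in a sufficiently saturated model $K$ of $\cT$. The letter $N$ denotes a small elementary substructure, and $A$ a small set of possibly imaginary parameters. \emph{Definable} means definable with parameters.

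\begin{fact}\label{fact:basic}
\begin{enumerate}
\item A substructure of $K$ that is a real closed field is an elementary substructure. Hence $\cT$ has definable Skolem functions, and $N\langle a\rangle:=\dcl(Na)\cap K\prec K$ for each tuple $a$ in $K$.
\item Every definable subset of $K$ is a finite Boolean combination of intervals and balls.
\item The group $\Gamma$ is stably embedded and is a pure divisible ordered group with constants. In case \textup{(II)}, $\Kt$ is stably embedded and is a pure real closed field with constants.
\item Discrete definable sets are finite. Every nonempty definable subset of $K^n$ has a \emph{smooth point}, around which it is the graph of a $C^1$ map on an open subset of a coordinate subspace. A $\emptyset$-definable map $K^n\to K^m$ is locally Lipschitz on each piece of some finite $\emptyset$-definable partition of $K^n$.
\end{enumerate}
\end{fact}

In case (I), parts (1)--(3) are in \cite{DMM,DL,D97}. In case (II), parts (1) and (3) follow from \cite[Theorem 6.3.7]{CL}, and (2) is shown in the proof of weak o-minimality in \cite[Section 4.2]{CH}. Part (4) holds because $\cT$ is $1$-h-minimal \cite[Sections 5 and 6]{CHR}. For its last assertion, the supremum Jacobian property makes a $\emptyset$-definable map Lipschitz around each $\dcl$-independent tuple. One then writes an arbitrary tuple as a function of a maximal independent subtuple and applies compactness.

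By (2), the induced structures on $\Kt$ and $\Gamma$ are o-minimal. Every nonempty $A$-definable subset of $\Gamma^n$ has an $A$-definable point. Since $H$ is spherically complete, every definable chain of balls has nonempty intersection.

\subsection{Analytic functions}

A \emph{residual box} is a set $\res^{-1}(V)\subseteq(\Ko)^d$, where $V$ is a bounded open box in $\Kt^d$. For $d=1$ we call it a \emph{residual interval}. Until Section \ref{sec:further}, and also there unless we say otherwise, \emph{near $a$} means on some residual box containing $a$.

The \emph{primitive functions} are the following.
\begin{itemize}
\item The ring operations, and inversion on the units of $\Ko$.
\item The analytic function symbols, on $[-1,1]^m$ in case (I) and on $(\Ko)^m\times(\Koo)^n$ in case (II).
\item The root functions, sending $(a_0,\dots,a_m,b,\eta)$ to the root of $P=\sum a_iY^i$ in $[b-\eta,b+\eta]$. The domain consists of the tuples from $\Ko$ such that $\eta$ is a positive unit, $P'$ takes unit values on this interval, and $P(b\pm\eta)$ are units of opposite sign.
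\end{itemize}
A \emph{term} is a composition of primitive functions. It is \emph{defined} at a point if the arguments of each primitive lie in its domain there.

\begin{definition}
A function on a residual box $B$ is \emph{analytic} if it is given by a term, with parameters from $K$, that is defined at every point of $B$. A \emph{germ} is a tuple of functions analytic near $0\in K^d$, for some $d$, considered up to restriction to smaller residual boxes. It is a germ \emph{into} $X$ if it takes values in $X$ near $0$.
\end{definition}

\begin{lemma}\label{lem:norm}
Let $f$ be analytic on a residual box $B$.
\begin{enumerate}
\item The partial derivatives of $f$ are analytic on $B$. The function $v(f)$ has a maximum $\|f\|$, which does not change when $B$ is replaced by a smaller residual box. If $\|f\|\le1$, then $f$ induces a $C^1$ function on $\res(B)$, compatibly with partial derivatives.
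\item Suppose that $B$ is a residual interval containing $0$, and let $c_k$ be the Taylor coefficients of $f$ at $0$. There is $m\in\mathbb N$ such that, for $0<\lambda\le1$,
\[
\|f\|_\lambda:=\max_{u\in B,\ v(u)\le\lambda}v(f(u))=\max_{k\ge0}v(c_k)\lambda^k=\max_{k\le m}v(c_k)\lambda^k .
\]
In particular, $\|f\|_\lambda$ is continuous in $\lambda$ and $\|f-f(0)\|_\lambda=\lambda\|f'\|_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain rule gives the claim about derivatives. For the rest we first work in $H$, using expansions like those of \cite[Section 3]{CL}. Let $\cC$ be the ring of real analytic functions on $V=\res(B)$ in case (I), and the ring of Nash functions on $V$ in case (II). By Taylor expansion, a series $\sum t^\gamma f_\gamma\in\cC(\!(t^\R)\!)$ defines a function on $B$.

Every analytic function on $B$ has this form, by induction on terms. A series with values in $H^\circ$ can be written $g_0+h$, where $g_0\in\cC$ and $h$ has positive exponents. If the values lie in $H^{\circ\circ}$ then $g_0=0$, and if they are units then $g_0$ is invertible in $\cC$. This handles inversion. For a symbol $F$ in case (I), use $F(g_0+h)=\sum_\nu \partial^\nu F(g_0)h^\nu/\nu!$. In case (II), the substituted series converges $t$-adically. For a root function, the residual root lies in $\cC$ by the implicit function theorem, and it lifts by Hensel's lemma.

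If $f\ne0$, its leading coefficient $f_\gamma$ vanishes on no open subset of $V$, which gives (1). Also, $f_\gamma$ has finite order $m$ at $0$. So $v(c_k)\le\|f\|$ for all $k$, with equality first at $k=m$. As $f(u)=\sum c_ku^k$ on $H^{\circ\circ}$, we get (2).

For a fixed term, $m$ is bounded independently of the parameters. Indeed, it is the slope at $1$ of the function $\lambda\mapsto\|f\|_\lambda$, and by Fact \ref{fact:basic}(3) a definable family of functions on $\Gamma$ has only finitely many slopes. For each term the assertions are therefore first order, and they transfer to $K$.
\end{proof}

By (1), if $\sigma$ is a $\Ko$-valued germ and $f$ is analytic near $\sigma(0)$, then $f\circ\sigma$ is a germ.

\subsection{Generic points}

An element $\xi\in\Ko$ is \emph{generic over $N$} if $\res\xi\notin\res(N^\circ)$.

\begin{lemma}\label{lem:generic}
Let $\xi$ be generic over $N$.
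\begin{enumerate}
\item An $N$-definable set containing $\xi$ contains all points near $\xi$.
\item Every $N$-definable function $K\to K$ is analytic near $\xi$.
\item If $s$ is generic over $N\langle\xi\rangle$, then $\xi$ is generic over $N\langle s\rangle$.
\item Let $I$ be an $N$-definable open ball around $0$, and let $\rho\in I$ be larger than every element of $I\cap N\langle\xi\rangle$. Then $\xi$ is generic over $N\langle\rho\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Fact \ref{fact:basic}(2), applied in $N$.

For (2), let $R$ be the set of values $f(\xi)$, with $f$ an $N$-definable function analytic near $\xi$. By (1) the value determines $f$ near $\xi$, so it suffices to show that $R=N\langle\xi\rangle$. The ring $R$ contains $N$ and $\xi$, and by (1) it is closed under the analytic symbols.

Let $f$ be such a function, with $f(\xi)\neq0$. The maximum of $v(f)$ on small residual intervals around $u$ is an $N$-definable partial function of $\res u$, equal to $\|f\|$ near $\xi$. By o-minimality of $\Kt$, this function takes only finitely many values on sets with interior. So $\|f\|\in v(N)$. By (1) and Lemma \ref{lem:norm}, $\xi$ is not in the $N$-definable set $\{v(f)<\|f\|\}$. Thus $v(f)=\|f\|$ near $\xi$, and $R$ is a field with value group $v(N^\times)$.

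Now let $y\in\Ko$ be a root of $P\in R^\circ[Y]$ with $P'(y)$ a unit. Write $y=y(\xi)$ for an $N$-definable function $y(u)$. For $u$ near $\xi$, the residue of $y(u)$ is a root of a nonzero polynomial depending only on $\res u$. By o-minimality of $\Kt$, these roots are given around $\res\xi$ by finitely many continuous $N$-definable functions. By (1), $\res y(u)$ follows one of them. So near $\xi$, $y(u)$ is a root function of the coefficients of $P$, with constant $b$ and $\eta$. Hence $y\in R$.

It follows that $R$ is henselian and that its residue field is algebraically closed in $\Kt$. So $R$ is real closed, and $R=N\langle\xi\rangle$ by Fact \ref{fact:basic}(1).

By (2), the residue field of $N\langle\xi\rangle$ is $\dcl(N,\res\xi)\cap\Kt$, and likewise for $s$. So (3) is the exchange property in the o-minimal structure $\Kt$.

For (4), suppose that $\xi-f(\rho)\in\Koo$ with $f$ definable over $N$. By weak o-minimality, the same holds for all $\rho'$ in a final segment of $I$. Then $\res\xi$ is the eventual value of $\res f$ on $I$, so it is $N$-definable, a contradiction.
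\end{proof}

\begin{lemma}\label{lem:joint}
Let $\xi$ be generic over $N$, let $s^0\in(\Ko)^d$, and let $Z\subseteq K\times K^d\times K$ be $N$-definable. Suppose that some function $g$, analytic near $s^0$, satisfies $(\xi,s,g(s))\in Z$ for $s$ near $s^0$. Then there are $N'\succ N$, with $\xi$ generic over $N'$, and an $N'$-definable function $G$, analytic near $(\xi,s^0)$, such that $(\tau,s,G(\tau,s))\in Z$ for $(\tau,s)$ near $(\xi,s^0)$.
\end{lemma}

\begin{proof}
Go through the coordinates of $s^0$, adjoining each to the model if it is generic over the current model together with $\xi$. By Lemma \ref{lem:generic}(3), $\xi$ is generic over the resulting model $N'$, and some $s^1$ in $N'\langle\xi\rangle$ has the same residue as $s^0$.

There are a term $E$, parameters $p$ and a residual box $B\ni s^1$ such that $E(s,p)$ is defined and $(\xi,s,E(s,p))\in Z$ for all $s\in B$. For fixed $E$ this is first order, so we may take $p$ and the corners of $B$ in $N'\langle\xi\rangle$. They are then values at $\xi$ of $N'$-definable functions, analytic near $\xi$. The same statement holds for $p(\tau)$ and $B(\tau)$ when $\tau$ is near $\xi$. By Lemma \ref{lem:norm}(1), these $B(\tau)$ contain a fixed residual box around $s^0$. Put $G(\tau,s)=E(s,p(\tau))$.
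\end{proof}

Call a tuple \emph{generic over $N$} if each entry is generic over the model generated by $N$ and the preceding entries. Induction on the length, with Lemma \ref{lem:joint} applied to a graph, gives the following.

\begin{corollary}\label{cor:generic}
If the tuple $a$ is generic over $N$, every $N$-definable function is analytic near $a$. In particular, an $N$-definable set containing $a$ contains all points near $a$.
\end{corollary}

\section{Analytic boxes}\label{sec:boxes}

\subsection{Segments and boxes}

A \emph{shape} is one of the following sets $D$, where $r\in\Gamma$ is its \emph{radius}:
\[
\{0\},\qquad \{v(y)<r\},\qquad \{v(y)\le r\},\qquad \pm\{y>0: v(y)=r\}.
\]
The first is called \emph{null}, the second \emph{open}, and the others \emph{closed}. Those of the last form are \emph{half-spheres}. Let $I(D)$ be the $\Ko$-module generated by $D$. A \emph{segment} is a set $c+D$, and $c$ is a \emph{centre} of it. Two centres differ by an element of $I(D)$. By Lemma \ref{lem:norm}(1),
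\begin{equation}\label{eq:open}
\text{a germ $w$ into $I(D)$ with $w(0)\in D$ is a germ into $D$.}
\end{equation}
An $A$-definable segment is \emph{rigid over $A$} if it is null or open and has no proper nonempty $A$-definable subset.

\begin{lemma}\label{lem:segment}
Every nonempty $A$-definable subset of $K$ contains an $A$-definable segment that is closed or rigid over $A$. An $A$-definable open segment that is not rigid contains an $A$-definable closed one.
\end{lemma}

\begin{proof}
Let $C$ be the first convex component of the set. Each end of $C$ is infinite or is an end of a ball. The ball is determined by its end, so it is $A$-definable. If $C=K$ or $C$ contains one of these balls, then $C$ contains an $A$-definable segment.

Otherwise $C$ is the set between two disjoint balls, or the set of points on one side of a ball $B$ inside $K$ or inside a larger ball. In the first case, $C$ contains the open ball around the midpoint whose radius is the distance between the two balls. In the second, $C$ contains a half-sphere around $B$ of $A$-definable radius.

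Finally, if an open segment is not rigid, an end of a proper $A$-definable subset gives a smaller $A$-definable ball inside it. Take a half-sphere of intermediate radius around that ball.
\end{proof}

Let $S=(S(x))_{x\in F}$ be a definable family of segments of one shape $D$, and put $F\ltimes S=\{(x,y):x\in F,\ y\in S(x)\}$. A \emph{centre along} a germ $\psi$ into $F$ is a germ $g$ with $S(\psi(u))=g(u)+D$ near $0$. We say that $S$ is \emph{analytic over $F$} if there is a centre along every germ into $F$. This property passes to subsets of $F$. For the family of points $\{h(x)\}$, it says that $h\circ\psi$ is always a germ; we then call $h$ \emph{analytic along $F$}.

\begin{definition}
A \emph{box} in $K^n$ is a set $X=X_n$ built from $X_0=K^0$ by $X_j=X_{j-1}\ltimes S_j$, where $S_j$ is a definable family of segments of one shape $D_j$. We write $I_j=I(D_j)$ and call the index $j$ null, open or closed according to $D_j$. The box is \emph{analytic} if each $S_j$ is analytic over $X_{j-1}$.

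An $A$-definable box is \emph{reduced} if $S_j(x)$ is rigid over $Ax$ for every $j$ that is not closed and every $x\in X_{j-1}$.
\end{definition}

\subsection{Charts and tangent modules}

Let $X$ be an analytic box. We define the \emph{charts} of $X_j$ by induction. They are the germs
\[
\varphi(s_1,\dots,s_j)=\bigl(\varphi'(s_{<j}),\ g(s_{<j})+y+\rho s_j\bigr),
\]
where $\varphi'$ is a chart of $X_{j-1}$, $g$ is a centre along $\varphi'$, $y\in D_j$ and $\rho\in I_j$, with $\rho\ne0$ unless $j$ is null. By \eqref{eq:open}, $\varphi$ is a germ into $X_j$. It is a chart \emph{at} $\varphi(0)$.

\begin{lemma}\label{lem:chart}
Let $\psi^1,\dots,\psi^l$ be germs into $X$ with value $x$ at $0$. There are a chart $\varphi$ at $x$ and $\Ko$-valued germs $\sigma^i$, vanishing at $0$, such that $\psi^i=\varphi\circ\sigma^i$. If two of the $\psi^i$ have the same $k$-jet at $0$, so do the corresponding $\sigma^i$.
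\end{lemma}

\begin{proof}
Suppose that the first $j-1$ coordinates factor through $\varphi'$. Take a centre $g$ along $\varphi'$ and put $y=x_j-g(0)$. The germs $\psi^i_j-g\circ\sigma^i_{<j}-y$ vanish at $0$ and take values in $I_j$. Their norms are attained, so they are bounded by $v(\rho)$ for some $\rho\in I_j$. Divide them by $\rho$ to get $\sigma^i_j$, or put $\sigma_j^i=0$ if $j$ is null.
\end{proof}

For $x_1\in X_1$ and $\lambda\in\Gamma$, say that a box is \emph{analytic at $(x_1,\lambda)$} if, for $j\ge2$, there are centres along all germs $\psi$ into $X_{j-1}$ with $\psi_1(0)=x_1$ and $\|\psi_1-x_1\|\le\lambda$.

\begin{lemma}\label{lem:witness}
Let $(X^p)_p$ be an $A$-definable family of boxes. The set of $p$ for which $X^p$ is analytic is a union of $A$-definable sets. On each of them, the charts in Lemma \ref{lem:chart} can be taken from one $A$-definable family. The set of $(p,x_1,\lambda)$ such that $X^p$ is analytic at $(x_1,\lambda)$ is also a union of $A$-definable sets.
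\end{lemma}

\begin{proof}
Let $X^p$ be analytic. We choose finite sets of terms $\mathcal E_1,\dots,\mathcal E_n$ in turn. The charts of $X^p_{j-1}$ whose centres come from $\mathcal E_1,\dots,\mathcal E_{j-1}$ form a definable family. There is a centre along each of them, so by saturation a finite set $\mathcal E_j$ of terms provides all these centres.

That $\mathcal E_1,\dots,\mathcal E_n$ have this property is an $A$-definable condition on $p$. It implies analyticity. Indeed, by the proof of Lemma \ref{lem:chart}, any germ into $X_{j-1}^p$ is $\varphi\circ\sigma$ for a chart $\varphi$ in the family. If $g$ is a centre along $\varphi$, then $g\circ\sigma$ is a centre along the given germ.

For the last assertion, use only charts whose first coordinate is $x_1+\rho s_1$ with $v(\rho)\le\lambda$.
\end{proof}

The \emph{tangent module} of an analytic box $X$ at $x$ is
\[
T_xX=\{\psi'(0):\psi\text{ is a one-variable germ into $X$ with }\psi(0)=x\}.
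\]
It is the union of the sets $d\varphi_0((\Ko)^n)$ over all charts $\varphi$ at $x$. By Lemmas \ref{lem:chart} and \ref{lem:witness}, it is a $\Ko$-module, uniformly definable in $x$.

\begin{lemma}\label{lem:tangent}
Let $X$ be an analytic box and $x\in X$.
\begin{enumerate}
\item The projection $T_{x_{\le j}}X_j\to T_{x_{<j}}X_{j-1}$ is onto, with kernel $\{0\}\times I_j$.
\item There are linear forms $\theta_j=dx_j-\sum_{i<j}a_{ij}dx_i$ over $K$ such that $T_xX=\{w:\theta_j(w)\in I_j\text{ for all }j\}$.
\item Let $\psi$ be a one-variable germ into $X$ with $\psi(0)=x$, and let $k\ge0$. The $(k+1)$st Taylor coefficients of the germs into $X$ with the same $k$-jet as $\psi$ form a coset of $T_xX$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the triangular form of charts.

For (2), suppose that $\theta_1,\dots,\theta_{j-1}$ have been found. They identify $T_{x_{<j}}X_{j-1}$ with $\prod_{i<j}I_i$. By (1), $T_{x_{\le j}}X_j$ is the graph of a definable $\Ko$-linear map from this product to $K/I_j$. We must show that its restriction $h$ to each $I_i$ is multiplication by an element of $K$. If $I_i\neq0$, the sets $\{b: b\rho\in h(\rho)\}$, for $0\ne\rho\in I_i$, form a definable chain of balls. Any $b$ in their intersection will do.

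For (3), factor two germs with the same $k$-jet through one chart $\varphi$. Their next coefficients differ by an element of $d\varphi_0((\Ko)^n)$. Conversely, given $w\in T_xX$, choose $\varphi$ such that $\psi=\varphi\circ\sigma$ and $w=d\varphi_0(p)$ with $p\in(\Ko)^n$. The germ $\varphi(\sigma(u)+u^{k+1}p)$ shifts the coefficient by $w$.
\end{proof}

\subsection{Existence of analytic boxes}

The next lemma says that a family of analytic boxes varies analytically at a generic parameter.

\begin{lemma}\label{lem:family}
Let $\xi$ be generic over $N$. Let $(Y^\tau)_\tau$ be an $N$-definable family of boxes with fixed shapes $D_j$ and segments $S_j(\tau,\cdot)$, such that $Y^\xi$ is analytic. Let $\psi=(\psi_0,\dots,\psi_{j-1})$ be a germ such that $\psi_0$ is $\Ko$-valued, $\psi_0(0)=\xi$, and $(\psi_1,\dots,\psi_{j-1})\in Y^{\psi_0}_{j-1}$ near $0$. Then $S_j$ has a centre along $\psi$.
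\end{lemma}

\begin{proof}
By induction on $i<j$, we construct a model $N_i\succ N$ over which $\xi$ is generic, a $\Ko$-valued germ $\sigma=(\sigma_1,\dots,\sigma_i)$, and an $N_i$-definable map $\Theta(\tau,s)$ such that
\begin{itemize}
\item near $(\xi,\sigma(0))$, the map $\Theta$ is analytic and $\Theta(\tau,s)\in Y^\tau_i$;
\item $(\psi_1,\dots,\psi_i)=\Theta(\psi_0,\sigma)$.
\end{itemize}
For $i=0$ there is nothing to do. Assume the data given for $i$.

Since $Y^\xi$ is analytic, $S_{i+1}(\xi,\Theta(\xi,s))$ has an analytic centre for $s$ near $\sigma(0)$. By Lemma \ref{lem:joint}, after enlarging $N_i$ there is an $N_i$-definable $G$, analytic near $(\xi,\sigma(0))$, with
\[
S_{i+1}(\tau,\Theta(\tau,s))=G(\tau,s)+D_{i+1}.
\]
If $i+1=j$, then $G(\psi_0,\sigma)$ is the required centre.

Otherwise $w=\psi_{i+1}-G(\psi_0,\sigma)$ is a germ into $D_{i+1}$. We choose $\rho\in I_{i+1}$ with $v(\rho)\ge\|w\|$. If $D_{i+1}$ is null, take $\rho=0$. If it is closed, take a generator of $I_{i+1}$ in $N$. If it is open, choose $\rho$ as in Lemma \ref{lem:generic}(4), so that $\xi$ stays generic over $N_{i+1}=N_i\langle\rho\rangle$. Put $\sigma_{i+1}=w/\rho$, or $0$ in the null case, and append the coordinate $G(\tau,s)+\rho s_{i+1}$ to $\Theta$. By \eqref{eq:open}, both conditions hold for $i+1$.
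\end{proof}

\begin{proposition}\label{prop:regular}
Let $F\subseteq K^n$ be nonempty and $A$-definable, and let $S$ be an $A$-definable family of segments of one shape over $F$. There is an $A$-definable box $X\subseteq F$ such that $X\ltimes S$ is analytic.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $A$ at once. The case $n=0$ is trivial. Let $x$ be in the projection of $F$ to the first coordinate. By induction over $Ax$, the fibre $F_x$ contains an $Ax$-definable box $Y^x$ with $Y^x\ltimes S$ analytic. By Lemma \ref{lem:witness}, this extends to an $A$-definable family of such boxes, with $x$ ranging over a nonempty $A$-definable set.

The tuple of radii of $Y^x$ takes some $A$-definable value. Restricting to that level set, we may assume that the shapes do not depend on $x$. By Lemma \ref{lem:segment}, we may also assume that $x$ ranges over a segment $S_1$ that is closed or rigid over $A$. Let $Z$ be the box with first segment $S_1$ and fibres $Y^x\ltimes S$. If $S_1$ is a point, $Z$ is analytic and we are done. Otherwise let $r$ be the radius of $S_1$.

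Call $(x,\lambda)$ \emph{good} if $Z$ is analytic at $(x,\lambda)$. The good pairs form a union of $A$-definable sets, and goodness persists when $\lambda$ decreases. By Lemma \ref{lem:family}, the pair $(x_0+\rho\xi,v(\rho))$ is good whenever $x_0+\rho\xi\in S_1$ and $\xi$ is generic over a model containing $x_0$, $\rho\neq0$ and representatives for $A$.

Suppose that $S_1$ is closed. Taking a centre $x_0$ and $v(\rho)=r$, we find $x\in S_1$ with $(x,r)$ good. So there is a nonempty $A$-definable set of such $x$, and it contains an $A$-definable segment $S_1'$. Every germ into $S_1'$ varies by at most $r$. Hence the part of $Z$ over $S_1'$ is analytic.

Suppose that $S_1$ is open and rigid. Choose $\lambda<r$ above all $A$-definable elements of $\Gamma$ below $r$. Taking $x_0\in S_1$ and $v(\rho)=\lambda$, we find a good pair $(x,\lambda)$. It lies in an $A$-definable set $W$ of good pairs. For $x'\in S_1$ put
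\[
\ell(x')=\sup\{\lambda'<r:(x',\lambda')\in W\},
\]
with $\sup\emptyset=0$. This function takes an $A$-definable value, and by rigidity it is constant. The constant lies between $\lambda$ and $r$, so it equals $r$. Thus $(x',\lambda')$ is good for all $x'\in S_1$ and $\lambda'<r$. Norms of germs are attained, so $Z$ is analytic.
\end{proof}

\begin{theorem}\label{thm:boxes}
Let $F\subseteq K^n$ be nonempty, and let $F$ and $h\colon F\to K^l$ be $A$-definable. There is a reduced analytic $A$-definable box $X\subseteq F$ along which $h$ is analytic.
\end{theorem}

\begin{proof}
Applying Proposition \ref{prop:regular} to the coordinates of $h$ in turn, we may assume that $h$ is analytic along $F$. We now use induction on $n$, writing $F_x\subseteq K$ for the fibre over $x\in K^{n-1}$.

If some $F_x$ contains an $Ax$-definable closed segment, choose one. If none does, choose any nonempty $F_x$ and a segment in it that is rigid over $Ax$. In either case, extend this segment to an $A$-definable family $S(x)\subseteq F_x$ of one shape, over a nonempty $A$-definable set $F'$. In the second case every $S(x)$ is rigid over $Ax$, by Lemma \ref{lem:segment}.

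By Proposition \ref{prop:regular}, we may shrink $F'$ so that $S$ is analytic over it. By induction, $F'$ contains a reduced analytic box $X'$. Take $X=X'\ltimes S$.
\end{proof}

\section{Pfaffian systems and their leaves}\label{sec:leaves}

\begin{definition}
A \emph{Pfaffian system} on a definable set $U\subseteq K^n$ consists of one condition of the form \eqref{eq:system} for each $j\le n$, with $a_{ij}\colon U\to K$ and $r_j\colon U\to\Gamma$ definable. We call $j$ \emph{null}, \emph{open} or \emph{closed} in the three respective cases. For null $j$ we require the $a_{ij}$ to be locally Lipschitz on $U$. Let $\Lambda_x\subseteq K^n$ be the module of vectors satisfying the conditions at $x$.
\end{definition}

A one-variable germ $\gamma$ into $U$ is \emph{horizontal} if, near $0$, we have $\gamma'(u)\in\Lambda_{\gamma(u)}$ and the strict inequalities hold uniformly. The latter means that there is $\mu<1$ with
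\[
v\bigl(\theta_j(\gamma'(u))\bigr)\le\mu\, r_j(\gamma(u))\qquad\text{for all open }j,
\]
where $\theta_j$ is evaluated at $\gamma(u)$. A \emph{path} is a definable map on a residual interval that is analytic near each point. It is horizontal if all its germs are. The \emph{leaves} are the classes of the equivalence relation on $U$ generated by lying on a common horizontal path.

\begin{definition}\label{def:integrable}
An \emph{integral box} is an analytic box $X\subseteq U$ such that $T_xX=\Lambda_x$ for all $x\in X$, and such that the $a_{ij}$ with $j$ open are analytic along $X$. The system is \emph{integrable} if $U$ has a definable partition into integral boxes.
\end{definition}

On an integral box, each index has the same kind for the box as for the system. For $j$ not null, $r_j$ is constant and equal to the radius of $D_j$.

\begin{proposition}\label{prop:stay}
Let $X$ be an integral box and $\gamma$ a horizontal germ with $x=\gamma(0)\in X$. Then $\gamma$ is a germ into $X$.
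\end{proposition}

\begin{proof}
We enlarge in three steps the set on which $\gamma$ is known to lie in $X$.

\smallskip\noindent\textbf{Step 1:} \emph{$\gamma(u)\in X$ for $v(u)$ small.} Take a chart $\varphi$ at $x$. Replace $\gamma(u)$ by $\gamma(\varepsilon u)$ with $v(\varepsilon)$ small. Solving for one coordinate at a time and using Lemma \ref{lem:norm}(2), we find a $\Ko$-valued germ $\sigma$, vanishing at $0$, such that $\tilde\gamma=\varphi\circ\sigma$ agrees with $\gamma$ in all coordinates that are not null. Put $z=\gamma-\tilde\gamma$.

For null $j$, the form $\theta_j$ at $\gamma(u)$ kills $\gamma'(u)$, and the form $\theta_j$ at $\tilde\gamma(u)$ kills $\tilde\gamma'(u)$. The forms are triangular with locally Lipschitz coefficients. So there is $C\in\Gamma$ with $v(z'(u))\le C\,v(z(u))$ for $v(u)$ small. For small $\lambda$ this gives $\|z'\|_\lambda\le C\lambda\|z'\|_\lambda$. Hence $z=0$.

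\smallskip\noindent\textbf{Step 2:} \emph{$\gamma(\Koo)\subseteq X$.} Let $\lambda_0\le1$ be maximal such that $\gamma(u)\in X$ for $v(u)<\lambda_0$. It exists by Step 1 and o-minimality of $\Gamma$. Suppose that $\lambda_0<1$. We show by induction on $j$ that there is $\lambda\in(\lambda_0,1)$ with $\gamma_{\le j}(u)\in X_j$ for $v(u)\le\lambda$. For $j=n$ this is a contradiction.

Let $\lambda$ work for $j-1$, and take $\varepsilon$ with $v(\varepsilon)=\lambda$. Let $g$ be a centre along $\gamma_{<j}(\varepsilon u)$. Put $w(u)=\gamma_j(\varepsilon u)-g(u)$ and $\kappa=\lambda_0/\lambda<1$.

If $v(u_0)<\kappa$, then $\gamma(\varepsilon u_0)\in X$ and $w(u_0)\in D_j$. At $u_0$, the derivative of $\gamma_{\le j}(\varepsilon u)$ is tangent to $X_j$, by horizontality. So is the derivative of $(\gamma_{<j}(\varepsilon u),g(u)+w(u_0))$, because this curve lies in $X_j$ and passes through the same point. By Lemma \ref{lem:tangent}(1), $w'(u_0)\in I_j$.

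If $j$ is null, $w$ is therefore constant. Otherwise Lemma \ref{lem:norm}(2) gives $\|w-w(0)\|_\kappa\le\kappa r_j<r_j$, and by continuity $\|w-w(0)\|_{\kappa'}<r_j$ for some $\kappa'\in(\kappa,1)$. In both cases $w(u)\in D_j$ for $v(u)\le\kappa'$, for some such $\kappa'$. So $\kappa'\lambda$ works for $j$.

\smallskip\noindent\textbf{Step 3:} \emph{$\gamma$ is a germ into $X$.} We first claim that, for every $k$, some germ $\tilde\gamma$ into $X$ has the same $k$-jet as $\gamma$. For $k=0$ take a constant germ. Given $\tilde\gamma$ for $k$, let $p$ be the $(k+1)$st Taylor coefficient of $\gamma-\tilde\gamma$. By Lemma \ref{lem:tangent}(3), it suffices to show that $\theta_j(p)\in I_j$ for all $j$, with $\theta_j$ evaluated at $x$.

For $0\ne\varepsilon\in\Koo$, both $\gamma(\varepsilon u)$ and $\tilde\gamma(\varepsilon u)$ are germs into $X$, by Step 2. So $\varepsilon^{k+1}p\in T_xX$ for all such $\varepsilon$. This gives $\theta_j(p)\in I_j$ when $j$ is null or closed.

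Let $j$ be open. Put $b(u)=\theta_j(\gamma'(u))$ and $\tilde b(u)=\theta_j(\tilde\gamma'(u))$, with the form evaluated along $\gamma$ and $\tilde\gamma$ respectively. Since $\tilde b$ is a germ into $I_j$, its Taylor coefficients $\tilde b_l$ lie in $I_j$. Each $b(\varepsilon u)$ is a germ of norm at most $\mu r_j$. Letting $v(\varepsilon)$ tend to $1$, we get $v(b_l)\le\mu r_j$, so $b_l\in I_j$ as well.

Now factor $\gamma(\varepsilon u)$ and $\tilde\gamma(\varepsilon u)$ through one chart. As $a_{ij}$ is analytic along $X$, the functions $a_{ij}\circ\gamma$ and $a_{ij}\circ\tilde\gamma$ have the same $k$-jet. Therefore
\[
(k+1)\,\theta_j(p)=b_k-\tilde b_k\in I_j,
\]
which proves the claim.

Assume inductively that $\gamma_{<j}$ is a germ into $X_{j-1}$. Let $g$ be a centre along it and put $w=\gamma_j-g$. Given $k$, choose $\tilde\gamma$ as in the claim. Write $\gamma_{<j}=\varphi\circ\sigma$ and $\tilde\gamma_{<j}=\varphi\circ\tilde\sigma$ for one chart $\varphi$, and let $G$ be a centre along $\varphi$. Then $w$ has the same $k$-jet as
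\[
(\tilde\gamma_j-G\circ\tilde\sigma)+(G\circ\sigma-g),
\]
which is a germ into $I_j$. So all Taylor coefficients of $w$ lie in $I_j$. By Lemma \ref{lem:norm}(2) and \eqref{eq:open}, $w$ is a germ into $D_j$. Hence $\gamma_{\le j}$ is a germ into $X_j$.
\end{proof}

\begin{lemma}\label{lem:connected}
Any two points of an analytic box $X$ are joined by a finite chain of paths in $X$.
\end{lemma}

\begin{proof}
We prove this for $X_j$ by induction on $j$. Two points in one fibre of $X_j\to X_{j-1}$ are joined by an affine path, by convexity and \eqref{eq:open}. So it suffices to cover the domain $J$ of any path $\gamma$ in $X_{j-1}$ by finitely many residual intervals on which $\gamma$ lifts to a path in $X_j$.

Choose a definable $c\colon J\to K$ with $c(u)\in S_j(\gamma(u))$. By Lemma \ref{lem:generic}(2) and compactness, $c$ is analytic near every point outside finitely many residue classes. This gives lifts on the intervals between those classes. Near each exceptional class, a centre along $\gamma$ plus a fixed element of $D_j$ gives a lift.
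\end{proof}

\begin{theorem}\label{thm:leaves}
The boxes in any definable partition of $U$ into integral boxes are exactly the leaves. In particular, the leaves of an integrable $\emptyset$-definable system are the classes of a $\emptyset$-definable equivalence relation.
\end{theorem}

\begin{proof}
A germ $\gamma$ into an integral box has $\gamma'\in\Lambda_\gamma$. For open $j$, the function $\theta_j(\gamma')$ is a germ into $I_j$, so its norm is less than $r_j$. Thus $\gamma$ is horizontal. By Lemma \ref{lem:connected}, each box lies in a leaf.

Conversely, let $\gamma$ be a horizontal path. By Proposition \ref{prop:stay}, the box containing $\gamma(u)$ is a locally constant definable function of $\res u$. By o-minimality of $\Kt$ it is constant. So each leaf lies in a box.

If the system is $\emptyset$-definable, the partition is thus definable and invariant under automorphisms, hence $\emptyset$-definable.
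\end{proof}

\section{Elimination of imaginaries}\label{sec:EI}

A \emph{leaf sort} is the set of leaves of an integrable $\emptyset$-definable Pfaffian system.

\begin{theorem}\label{thm:EI}
Let $E$ be a $\emptyset$-definable equivalence relation on $V\subseteq K^n$. There are finitely many integrable $\emptyset$-definable Pfaffian systems, on disjoint subsets of $V$, such that each leaf is contained in an $E$-class and each $E$-class contains exactly one leaf.

Consequently $V/E$ is in $\emptyset$-definable bijection with a finite disjoint union of leaf sorts, and $\cT$ eliminates imaginaries in the leaf sorts.
\end{theorem}

\begin{proof}
Let $e\in V/E$, and let $F\subseteq V$ be the corresponding class. By Theorem \ref{thm:boxes}, $F$ contains a reduced analytic $e$-definable box. Choose such a box $X$ with as few closed indices as possible.

For $x\in X$, consider the set of coefficient tuples $(a_{ij})$ that describe $T_xX$ as in Lemma \ref{lem:tangent}(2). It is nonempty and uniformly definable from $e$ and $x$. Since $e$ is the class of $x$, it is uniformly definable from $x$ alone. Skolem functions give $\emptyset$-definable maps $a_{ij}\colon K^n\to K$ whose forms $\theta_j$ describe $T_xX$ at every $x\in X$.

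By Fact \ref{fact:basic}(4), there is a $\emptyset$-definable set $P$, meeting $X$, on which all $a_{ij}$ are locally Lipschitz. By Theorem \ref{thm:boxes} there is a reduced analytic $e$-definable box $X'\subseteq X\cap P$ along which all $a_{ij}$ are analytic. Write $S_j'$ and $I'_j$ for its segments and modules.

If $j$ is not closed for $X$, then $S'_j(x)=S_j(x)$ for all $x\in X'_{j-1}$, by rigidity. By the choice of $X$, the two boxes therefore have the same closed indices, and $I'_j=I_j$ for the other indices. Moreover $T_xX'\subseteq T_xX$.

We keep the forms $\theta_j$ for null and open $j$. For closed $j$ we replace $\theta_j$ by the corresponding form for $X'$, again chosen by $\emptyset$-definable Skolem functions. Then
\[
T_xX'\subseteq\{w:\theta_j(w)\in I'_j\text{ for all }j\}\qquad(x\in X').
\]
Equality holds by Lemma \ref{lem:tangent}(1) and induction on the coordinates.

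Write $X'=X^e$ as a member of a $\emptyset$-definable family. By Lemma \ref{lem:witness}, there is a $\emptyset$-definable set $Z\subseteq V/E$ containing $e$ such that the following hold for all $e'\in Z$:
\begin{itemize}
\item $X^{e'}$ is an analytic box, contained in $P$ and in the class $e'$, whose indices have the same kinds as those of $X'$;
\item the forms $\theta_j$ describe its tangent modules;
\item the $a_{ij}$ with $j$ open are analytic along it.
\end{itemize}
Let $U$ be the disjoint union of these boxes. For $x\in X^{e'}$ and $j$ not null, let $r_j(x)$ be the radius of the $j$th shape of $X^{e'}$. This defines a $\emptyset$-definable Pfaffian system on $U$, and the $X^{e'}$ partition $U$ into integral boxes. By Theorem \ref{thm:leaves}, they are its leaves.

By compactness, finitely many such sets $Z$ cover $V/E$. Shrinking them to make them disjoint finishes the proof.
\end{proof}

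\section{Further properties of the leaf sorts}\label{sec:further}

In this section we are in case (II) and assume that $\Q[x_1,\dots,x_m][\![\rho]\!]\subseteq A_{m,1}$ for all $m$. This holds for the rings of \cite{LR00}. Put $N_0=\dcl(\emptyset)\cap K$.

Let $\delta$ be a polynomial vector field over $\Q$ on affine $n$-space. Its formal flow $\exp(u\delta)$ has coordinates in $\Q[x][\![u]\!]$. So the \emph{infinitesimal orbits}
\[
e_\delta(b)=\{\exp(u\delta)\,b:u\in\Koo\},\qquad b\in(\Ko)^n,
\]
are the classes of a $\emptyset$-definable equivalence relation.

The \emph{dimension} of an interpretable set is the largest $d$ such that some nonempty open subset of $K^d$ injects definably into it. A quotient of a subset of $K^n$ has dimension at most $n$. The field has dimension $1$. The other geometric sorts are quotients with open classes, so they have dimension $0$.

\begin{theorem}\label{thm:unbounded}
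For every $d$, there is an imaginary that is not interdefinable with any finite tuple of elements from sorts of dimension at most $d$.
\end{theorem}

\begin{proof}
Choose an odd $m\ge3$ with $m>d+1$. Let $y'=M(x)y$ be the first order system attached to the equation $f^{(m)}=xf$. By Katz \cite[Theorem 4.2.7]{Katz}, its differential Galois group over $C(x)$ is $\mathrm{SL}_m(C)$, for $C$ algebraically closed of characteristic $0$. Let
\[
\delta=\partial_x+\sum_j(M(x)y)_j\,\partial_{y_j}.
\]
Its flow sends $b=(x,y)$ to $b_u=(x+u,Y(x,u)y)$, where $Y$ is the fundamental solution with $Y(x,0)=1$. Let $a\in(\Ko)^{1+m}$ be generic over $N_0$.

Suppose that $e_\delta(a)$ is interdefinable with a tuple as in the statement. Then there are $\emptyset$-definable maps $G_1,\dots,G_l$ to sorts of dimension at most $d$, defined on a union of orbits containing $a$, such that the fibres of $(G_1,\dots,G_l)$ are the orbits. Fix $i$. For $b=(x,y)$ put
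\[
C_b=\{y':G_i(x,y')=G_i(b)\},
\]
and let $W(b)\subseteq K^m$ be the tangent cone of $C_b$ at $y$. Since $C_{b_u}=Y(x,u)C_b$, we have
\begin{equation}\label{eq:invariant}
W(b_u)=Y(x,u)W(b).
\end{equation}

For fixed $x$, the set of $y$ that are not smooth points of $C_{(x,y)}$ has empty interior. Otherwise we could apply Fact \ref{fact:basic}(4) to the intersection of one fibre with that interior. By Corollary \ref{cor:generic}, $y$ is therefore a smooth point of $C_b$ for all $b=(x,y)$ near $a$, and $W(b)$ is a linear subspace of constant codimension $c$. Choose a Pl\"ucker coordinate of largest valuation at $a$. Near $a$, the space $W(b)$ is then the graph, over a fixed set of $m-c$ coordinates, of a matrix with $\emptyset$-definable, analytic, $\Ko$-valued entries.

Vary only the other $c$ coordinates of $y$, near $a$. On this transversal, $G_i$ has discrete and hence finite fibres. So it is injective on a nonempty open subset, and $c\le d$. If $c=0$ for every $i$, all the $G_i$ would be constant on a small ball around $a$ in the $y$-direction. This is impossible, since the points of that ball lie on distinct orbits. So we may fix $i$ with $1\le c\le d$.

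Differentiating \eqref{eq:invariant} at $u=0$ shows that sections of $W$ are stable under $w\mapsto\delta w-Mw$. We now reduce modulo $\Koo$. Let $C$ be the algebraic closure of the residue field of $N_0$, and let $(\bar x,\bar y)=\res a$. The entries of this tuple are algebraically independent over $C$. Let $L$ be the algebraic closure of $C(\bar x,\bar y)$, with the derivation $\delta$. By Fact \ref{fact:basic}(3), the matrix describing $W$ reduces to a matrix of algebraic functions. By Lemma \ref{lem:norm}(1), we obtain a subspace of $L^m$ of dimension $m-c$ that is stable under $\delta-M$.

The differential field $C(\bar x,\bar y)$ is isomorphic to the field generated over $C(x)$ by one nonzero solution of the system, because the $\mathrm{SL}_m$-orbit of such a solution has dimension $m$. The Galois group over it is the stabilizer of a nonzero vector in $\mathrm{SL}_m(C)$. This group is connected, so it is also the Galois group over $L$. Its invariant subspaces in $C^m$ have dimension $0$, $1$ or $m$. These correspond to the stable subspaces of $L^m$ \cite[Chapter 2]{PS}. But $1<m-c<m$, a contradiction.
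\end{proof}

\begin{proposition}\label{prop:remember}
Let $\delta$ and $\delta'$ be nonzero polynomial vector fields over $\Q$, and let $a$ and $a'$ be tuples of the corresponding lengths, each generic over $N_0$. If $e_\delta(a)$ and $e_{\delta'}(a')$ are interdefinable, then some Nash diffeomorphism between neighbourhoods of $\res a$ and $\res a'$ carries $\delta$ to a multiple of $\delta'$.
\end{proposition}

\begin{proof}
There is a $\emptyset$-definable bijection between sets of orbits that sends $e_\delta(a)$ to $e_{\delta'}(a')$. By Skolem functions, it and its inverse lift to $\emptyset$-definable maps $h$ and $h'$ on points. By Corollary \ref{cor:generic}, these are analytic near $a$ and $a'$.

Each orbit lies in one residue class. So $h$ and $h'$ induce mutually inverse $C^1$ maps between neighbourhoods of $\res a$ and $\res a'$. These maps are semialgebraic by Fact \ref{fact:basic}(3), and Nash because $\res a$ and $\res a'$ are generic.

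Since $h$ maps orbits into orbits, $dh_b(\delta(b))$ is proportional to $\delta'(h(b))$ for $b$ near $a$. The latter vector has nonzero residue. Reducing modulo $\Koo$ gives the result.
\end{proof}

\end{document}
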